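\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage[all]{xy}

\newtheorem{tthm}{Theorem}[section]
\newtheorem{qquestion}[tthm]{Question}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title[Exotic Contact Balls via Generating Functions]
{A Continuum of Exotic Contact Balls in $\mathbb{R}^{2n+1}$ via Generating Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
Building on an idea of Sandon \cite{S1}, we use generating functions to distinguish open contact manifolds. For every $n\geq 2$ we obtain a continuum of smoothly bounded open balls in the standard contact $\R^{2n+1}$ that are contactomorphic neither to $\R^{2n+1}$ nor to each other. This answers a question of Chekanov, van Koert and Schlenk \cite{CKS}. We also classify the domains $B^{2n}(R)\times S^1$ as abstract contact manifolds.
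\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $\cU$ be an open subset of the standard contact space $\big(\R^{2n+1},\xi_0=\ker(dz-ydx)\big)$, and suppose that $\cU$ is diffeomorphic to $\R^{2n+1}$. If $n=1$ then $\cU$ is contactomorphic to the whole space, because by a theorem of Eliashberg \cite{E2} there is only one tight contact structure on $\R^3$. Chekanov, van Koert and Schlenk showed that in every dimension the same conclusion holds for contact star-shaped domains, for instance for cuboids. They left the general case open, remarking that a positive answer seemed unlikely.

\begin{qquestion}[{\cite[Section 3]{CKS}}]\label{question}
Let $n\geq 2$. Is every open subset of $(\R^{2n+1},\xi_0)$ that is diffeomorphic to $\R^{2n+1}$ also contactomorphic to $(\R^{2n+1},\xi_0)$?
\end{qquestion}

A bounded domain can be shrunk into any Darboux chart by a contact dilation. A counterexample therefore cannot be recognized by its size, or by the failure to embed in some other contact manifold. We will see that there are nevertheless uncountably many counterexamples. In the statements below contactomorphisms need not preserve the coorientation, and nothing is assumed about their behavior near the boundary.

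\begin{tthm}\label{thm1}
For every $n\geq 2$ there is a smooth family $D_\theta$, $\theta\in(3,\infty)$, of smoothly embedded closed $(2n+1)$-balls in $(\R^{2n+1},\xi_0)$ whose interiors $\cU_\theta$ have the following properties.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item If $\theta\neq\theta'$ then $\cU_\theta$ and $\cU_{\theta'}$ are not contactomorphic.
\item There is a compact set $P\subset\cU_\theta$ such that no open set $\cV$ with $P\subset\cV\subset\cU_\theta$ is contactomorphic to $(\R^{2n+1},\xi_0)$. In particular $\cU_\theta$ itself is not.
\end{enumerate}
\end{tthm}

Thus $\R^{2n+1}$ carries a continuum of pairwise non-isomorphic contact structures, each of which embeds in every contact manifold of the same dimension. In particular they are all tight in the sense of \cite{BEM}, and any two of them embed in one another. By (ii) the phenomenon is also stable: a closed ball in $\cU_\theta$ that contains $P$ in its interior still has exotic interior after any sufficiently $\mathcal{C}^0$-small isotopy of its boundary. Every closed cooriented hypersurface can be made convex by such an isotopy \cite{HH,EP}, so the answer to Question \ref{question} is negative even for balls with convex boundary.

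Exotic tight contact structures on $\R^{2n+1}$, $n\geq 2$, were found by Fauteux-Chapleau and Helfer \cite{FH}. They extended contact homology to convex open manifolds, and used it to distinguish countably many punctured Brieskorn spheres. For even $n$ one such example was obtained independently by Uljarevi\'c \cite{Ul}. These manifolds are not constructed as subsets of the standard space. To our knowledge, neither an example inside the standard space nor an uncountable tight family was known before.

The same method applies to the prequantized balls $\widehat{B(R)}=B^{2n}(R)\times S^1$ in $\big(\R^{2n}\times S^1,\ker(dz-ydx)\big)$. Here $S^1=\R/\Z$ and $B^{2n}(R)=\{\,\pi(|x|^2+|y|^2)<R\,\}$, and we allow $R=\infty$. The squeezing properties of these domains have been much studied since the work of Eliashberg, Kim and Polterovich \cite{EKP}. Forgetting the ambient space, we get the following classification.

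\begin{tthm}\label{thm2}
For every $n\geq 1$, the domains $\widehat{B(R)}$ and $\widehat{B(R')}$ are contactomorphic if and only if $\frac1R-\frac1{R'}$ is an integer.
\end{tthm}

The case $n=1$ goes back to Eliashberg \cite{E1}, who used his shape invariant. The twist map that proves the ``if'' part appears in \cite{EKP}. What we add is the ``only if'' part for $n\geq 2$.

The idea behind the proofs comes from \cite{S1}. The critical points of the generating function of a contactomorphism are its translated points, and in general these are not respected by conjugation. Extending an observation of Bhupal \cite{B}, Sandon noticed that at certain distinguished levels the critical points are fixed points with trivial conformal factor. These are respected by conjugation, and so the homology of the generating function at those levels gives invariants of domains under ambient contact isotopies. We use the fact that such fixed points, together with their Maslov indices, can even be transported by a contactomorphism $\cU\rightarrow\cU'$ that has no extension at all. The generating function cannot be transported in this way. But it forces fixed points of certain indices to exist, and this conclusion makes sense for the abstract manifold $\cU$.

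Here is how this leads to Theorem \ref{thm1}. We regard $\R^{2n+1}$ as the complement of a point in $S^{2n+1}$, and associate groups $G_\ast(K)$ to every contact Hamiltonian $K$ on the sphere. We exhaust $\cU_\theta$ by the regions where certain Hamiltonians are non-negative. Up to any given period only one closed orbit matters in these regions, and its $k$-th iterate has index
\begin{equation}\label{indices}
\mu_k(\theta)=2k-(n-1)\big(2\lfloor k\theta\rfloor+1\big).
\end{equation}
A contactomorphism from $\cU_{\theta'}$ to $\cU_\theta$ would give a second exhaustion of $\cU_\theta$, with indices $\mu_k(\theta')$. We could then find Hamiltonians $K_1\leq K_2\leq K_3$ on the sphere, with $K_1$ and $K_3$ built from the first exhaustion and $K_2$ from the second, and hence a commutative diagram
\begin{equation}\label{diagram}
\vcenter{\xymatrix{
G_j(K_1)\ar[rr]\ar[dr] & & G_j(K_3)\\
& G_j(K_2).\ar[ur] & }}
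\end{equation}
The horizontal map is non-zero for $j=\mu_k(\theta)-1$ and $j=\mu_k(\theta)$. For negative $j$, the group at the bottom vanishes unless $j$ is one of the numbers $\mu_l(\theta')-1$ or $\mu_l(\theta')$. Exchanging the two exhaustions we find that the two sequences of indices agree, so that $\theta=\theta'$.

Several of our tools are borrowed. Homogeneous generating functions are due to Givental \cite{Gi} and Th\'eret \cite{Th1}, and were applied to the sphere in \cite{S2}. We use the version of Chaperon's broken trajectories \cite{Ch} that appears in \cite{A}. Our way of passing from a Hamiltonian that changes sign to a positive one is that of Cant and Uljarevi\'c \cite{CU}, who used it in Floer theory under a non-resonance condition inspired by \cite{EKP}. On closed manifolds, the use of index sequences to tell contact structures apart goes back to Ustilovsky \cite{Us}. We include proofs of the versions of these tools that we need. The main new ingredient is the construction of the balls $D_\theta$ and of their dynamics.

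In Section \ref{gf} we define and compute the groups $G_\ast(K)$. In Section \ref{domains} we use them to compare exhaustions of a domain. The balls $D_\theta$ are constructed in \ref{balls} and their periodic orbits are determined in \ref{orbits}. Theorems \ref{thm1} and \ref{thm2} are proved in \ref{proof1} and \ref{proof2} respectively.

\section{Generating Function Homology for Contact Flows of $S^{2n+1}$}\label{gf}

Background on contact topology can be found in \cite{Ge}. We begin by fixing our conventions.

Let $N=n+1$. On $\C^N$ we consider the real scalar product $\langle\cdot,\cdot\rangle$, the symplectic form $\omega=\langle i\,\cdot,\cdot\rangle$, its primitive $\lambda_z=\frac12\,\omega(z,\cdot)$ and the function $\rho(z)=|z|^2$. We identify the standard contact sphere $(S^{2n+1},\ker\lambda)$ with the space of rays in $\C^N\setminus 0$. The complement of a point in it is contactomorphic to $(\R^{2n+1},\xi_0)$, see \cite[Section 2.1]{Ge}. For a subset $\cU$ of the sphere, $C\cU\subset\C^N\setminus0$ denotes the cone over $\cU$. A \textbf{domain} is an open subset of the sphere. A coorientation preserving contactomorphism $f:\cU\rightarrow\cV$ between domains lifts to a unique diffeomorphism $\widehat f:C\cU\rightarrow C\cV$ that is positively homogeneous of degree 1 and preserves $\lambda$.

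By a \textbf{Hamiltonian} on $\cU$ we mean a smooth function $H:C\cU\rightarrow\R$ that is positively homogeneous of degree 2. The vector fields $X_H=i\nabla H$ are exactly the lifts of the contact vector fields of $\cU$. We have $\lambda(X_H)=H$, and the flow $\Phi_H^t$ of $X_H$ preserves $\lambda$ and $H$. A point $z\in C\cU$ has \textbf{period} $t>0$ if $\Phi^t_H(z)=z$. Periods need not be minimal, and a zero of $X_H$ has every period. Note that periodicity always refers to the flow in the cone. It means that the ray of $z$ is fixed by the contact flow and that the conformal factor there is trivial. In the language of \cite{S1}, the ray is a translated point of action $0$.

\subsection{Generating functions for homogeneous symplectomorphisms}\label{elementary}

Let $\sigma$ be a symplectomorphism of $\C^N\setminus0$ that is positively homogeneous of degree 1, so that $\sigma^\ast\lambda=\lambda$, and put $\sigma(0)=0$. We call $\sigma$ \textbf{small} if $\|d\sigma-\mathrm{id}\|<1$ everywhere on $\C^N\setminus 0$. Then $\sigma-\mathrm{id}$ is a contraction. Hence $z\mapsto w=\frac12\big(z+\sigma(z)\big)$ is a homeomorphism of $\C^N$, and a diffeomorphism away from $0$. Define
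$$f_\sigma(w):=\tfrac12\,\omega\big(z,\sigma(z)\big).$$
This function is homogeneous of degree 2 and smooth away from $0$. It is therefore of class $\mathcal{C}^{1,1}$, that is, $\mathcal{C}^1$ with locally Lipschitz derivative. For a smooth family $\sigma_s$ the same holds jointly in $(s,w)$.

\begin{lemma}\label{HJ}
We have $\nabla f_\sigma(w)=i\big(z-\sigma(z)\big)$. If $\sigma_s$ is a smooth family of small maps and $w=\frac12\big(z+\sigma_s(z)\big)$, then
$$(\partial_sf_{\sigma_s})(w)=\lambda\big((\partial_s\sigma_s)(z)\big).$$
If $\sigma_s=\Phi^t_{H_s}$, this number equals $\int_0^t(\partial_sH_s)\big(\Phi^{t'}_{H_s}(z)\big)\,dt'$.
\end{lemma}

\begin{proof}
Write $Z=\sigma(z)$. Since $\sigma$ preserves $\lambda$ we have $\omega(z,dz)=\omega(Z,dZ)$, so
$$\langle i(z-Z),dw\rangle=\tfrac12\,\omega(z-Z,dz+dZ)=\tfrac12\,\omega(z,dZ)+\tfrac12\,\omega(dz,Z)=df_\sigma.$$
Now differentiate in $s$ keeping $w$ fixed. Then $\dot Z=-\dot z$ and $\dot Z=d\sigma_s(\dot z)+(\partial_s\sigma_s)(z)$. Hence
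$$\partial_sf_{\sigma_s}=\tfrac12\,\omega(\dot z,Z)+\tfrac12\,\omega(z,\dot Z)=\lambda_Z(\dot Z)-\lambda_z(\dot z)=\lambda\big((\partial_s\sigma_s)(z)\big).$$
For the last statement, apply $\lambda$ to the variation of constants formula
$$\partial_s\Phi^t_{H_s}(z)=\int_0^t d\Phi_{H_s}^{t-t'}\Big(X_{\partial_sH_s}\big(\Phi^{t'}_{H_s}(z)\big)\Big)\,dt'.\qedhere$$
\end{proof}

Let $m\geq3$ be odd and let $\sigma_1,\dots,\sigma_m$ be small. Their \textbf{generating function} $F:\C^{Nm}\rightarrow\R$ is
$$F(v_1,\dots,v_m):=\sum_{j\in\Z/m}\Big(f_{\sigma_j}(w_j)+\tfrac12\langle v_j,iv_{j+1}\rangle\Big),\qquad w_j=\frac{v_j+v_{j+1}}2.$$
As $m$ is odd, $v\mapsto w$ is a linear isomorphism. We define $z_j$ by $w_j=\frac12\big(z_j+\sigma_j(z_j)\big)$.

\begin{lemma}\label{critical}
The map $v\mapsto z_1$ is a bijection from the non-zero critical points of $F$ to the non-zero fixed points of $\Phi=\sigma_m\circ\cdots\circ\sigma_1$. Near such a critical point $F$ is smooth, and the kernel of its Hessian is identified with $\ker\big(d\Phi(z_1)-\mathrm{id}\big)$.
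\end{lemma}

\begin{proof}
By Lemma \ref{HJ},
$$\nabla_{v_j}F=\tfrac12\nabla f_{\sigma_j}(w_j)+\tfrac12\nabla f_{\sigma_{j-1}}(w_{j-1})+i(w_j-w_{j-1})=i\big(z_j-\sigma_{j-1}(z_{j-1})\big).$$
This gives the bijection. At a non-zero critical point all $z_j$, and so all $w_j$, are non-zero. Thus $F$ is smooth near it and the $z_j$ are smooth coordinates there. Differentiating the formula gives the kernel.
\end{proof}

When all $\sigma_j$ are the identity, $F$ is a quadratic form $F_0$ with kernel of dimension $2N$. Its signature is zero, since complex conjugation changes $F_0$ into $-F_0$.

For a Hamiltonian $H$ on the whole sphere, choose $m$ so large that $\Phi^t_H$ is small for $0\leq t\leq\frac1m$. We denote by $F_H$ the generating function of $\sigma_1=\cdots=\sigma_m=\Phi_H^{1/m}$. Each of our arguments involves the generating functions of only finitely many compact families of Hamiltonians. It is understood that a single $m$, large enough for all of them, is used throughout the argument.

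\subsection{The index of a periodic point}\label{index}

We recall the Robbin--Salamon index \cite{RS} of a smooth path $A_t$, $t\in[0,1]$, in $\mathrm{Sp}(2N)$ with $A_0=\mathrm{id}$. A time $t$ is a crossing if $\ker(A_t-\mathrm{id})\neq0$. The crossing is regular if the quadratic form $\Gamma_t(\zeta)=\omega(\zeta,\dot A_t\zeta)$ on this kernel is non-degenerate. All crossings can be made regular by a small perturbation with fixed endpoints, and then
$$\mu(A)=\tfrac12\sign\Gamma_0+\sum_{0<t<1}\sign\Gamma_t+\tfrac12\sign\Gamma_1.$$
The index is invariant under homotopies with fixed endpoints and under conjugation by a constant matrix, and it is additive under direct sums. If $B$ is a loop based at the identity, with class $\deg B\in\pi_1\big(\mathrm{Sp}(2N)\big)=\Z$, then $\mu(BA)=\mu(A)+2\deg B$. For $c>0$ the path $e^{\pm2\pi ict}$ in $\mathrm{Sp}(2)$ has index $\pm2c$ if $c$ is an integer, and $\pm(2\lfloor c\rfloor+1)$ otherwise. The flow of a non-degenerate indefinite quadratic form on $\C$ has index $0$.

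The next lemma is a form of the classical relation between Morse and Maslov indices (see \cite{V,Th2,M}).

\begin{lemma}\label{signature}
Let $v$ be the critical point of $F_H$ that corresponds to a point $z$ of period $1$. Then the Hessian of $F_H$ at $v$ has signature $2\mu(A)$, where $A_t=d\Phi^t_H(z)$, $t\in[0,1]$.
\end{lemma}

\begin{proof}
For $s\in[0,1]$ let $Q_s$ be the generating function of the small linear maps $\sigma_j^s=A_{sj/m}A^{-1}_{s(j-1)/m}$. It is a quadratic form, and $Q_0=F_0$. Differentiating the first formula of Lemma \ref{HJ} shows that $Q_1$ is half the Hessian of $F_H$ at $v$. By Lemma \ref{critical}, $\ker Q_s$ is identified with $\ker(A_s-\mathrm{id})$.

A small perturbation of $A$ with fixed endpoints does not change the nullity of $Q_1$, and so it does not change its signature. We may therefore assume that all crossings are regular. Take the element of $\ker Q_s$ that corresponds to $\zeta\in\ker(A_s-\mathrm{id})$, so that $z_j=A_{s(j-1)/m}\zeta$. By Lemma \ref{HJ}, the Leibniz rule and the invariance of $\lambda$, the value of $\partial_sQ_s$ on it is
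$$\sum_j\lambda\big((\partial_s\sigma_j^s)z_j\big)=\lambda\big(\partial_s(\sigma^s_m\cdots\sigma^s_1)\zeta\big)=\tfrac12\,\Gamma_s(\zeta).$$
Adding up the jumps of the signature at the crossings gives $\sign Q_1-\sign Q_0=2\mu(A)$, and we know that $\sign Q_0=0$.
\end{proof}

\subsection{Homology groups of a Hamiltonian}\label{homology}

For a Hamiltonian $H$ on the sphere we set
$$E(H):=\{\,v\in\C^{Nm}\;|\;|v|=1,\ F_H(v)\geq0\,\},\qquad G_j(H):=\widetilde H_{j+Nm}\big(E(H);\Z_2\big).$$
By Euler's identity, a point of the unit sphere with $F_H=0$ is critical for the restriction of $F_H$ to the unit sphere if and only if it is critical for $F_H$. So $0$ is a regular value of this restriction exactly when $H$ has no point of period 1. The level $0$ thus plays the role that the integer levels have in \cite{S1}.

\begin{prop}\label{monotone}
\mbox{}
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
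\item If $H_0\leq H_1$ then $E(H_0)\subset E(H_1)$, so there is an induced homomorphism $G_\ast(H_0)\rightarrow G_\ast(H_1)$.
\item Let $H_s$, $s\in[0,1]$, be a smooth family of Hamiltonians without points of period $1$. Then $E(H_0)$ and $E(H_1)$ are homeomorphic. If moreover $\partial_sH_s\geq0$, the homomorphism in (i) is an isomorphism.
\end{enumerate}
\end{prop}

\begin{proof}
Part (i) is Lemma \ref{HJ} applied to the segment from $H_0$ to $H_1$.

For (ii), write $F_s$ for the restriction of $F_{H_s}$ to the unit sphere. Let $\beta:\R\rightarrow[0,1]$ be smooth, equal to $1$ near $0$, and supported in an interval that contains no critical value of any $F_s$. The time-dependent vector field $-\beta(F_s)\,(\partial_sF_s)\,\nabla F_s/|\nabla F_s|^2$ is Lipschitz. Its flow $\psi_s$ satisfies
$$\tfrac d{ds}F_s(\psi_s)=\big(1-\beta(F_s(\psi_s))\big)\,(\partial_sF_s)(\psi_s),$$
so it preserves the sign of $F_s$ and maps $E(H_0)$ onto $E(H_s)$. If $\partial_sH_s\geq0$ then $E(H_s)\subset E(H_1)$ for all $s$. In this case $\psi_s$ is a homotopy from the inclusion $E(H_0)\subset E(H_1)$ to a homeomorphism.
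\end{proof}

We will compute these groups for the following class of Hamiltonians. From now on the letter $T$ denotes an element of $\{\frac32,\frac52,\dots\}$. For a Hamiltonian $H$ on a domain $\cU$, let $P(H)\subset\cU$ be the set of rays on which $H\geq0$. It is invariant under the flow of $H$.

\begin{defi}\label{simple}
A Hamiltonian $H$ on $\cU$ is \textbf{$T$-simple} if $P(H)$ is compact and the set of points of $CP(H)$ that have a period in $(0,T]$ is either empty or consists of the positive multiples of a single orbit $\gamma$ such that
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item $\gamma$ has minimal period $1$, and $H>0$ on $\gamma$;
\item $\dim\ker\big(d\Phi_H^k(z)-\mathrm{id}\big)=2$ for $z\in\gamma$ and all integers $1\leq k<T$.
\end{enumerate}
The \textbf{indices} of $H$ are the numbers $\mu_k=\mu\big(\{d\Phi^t_H(z)\}_{t\in[0,k]}\big)$, $1\leq k<T$. If there is no orbit, the list of indices is empty.
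\end{defi}

For a list $\mu=(\mu_1,\mu_2,\dots)$, which may be empty, finite or infinite, we put
$$\Sigma(\mu):=\{n\}\cup\bigcup_k\{\mu_k-1,\mu_k\}.$$
We call a non-empty list \textbf{descending} if $\mu_1<0$ and $\mu_{k+1}\leq\mu_k-2$ for all $k$. A descending list is determined by $\Sigma(\mu)$, since the negative elements of this set in decreasing order are $\mu_1,\mu_1-1,\mu_2,\mu_2-1,\dots$

\begin{prop}\label{computation}
Let $K$ be a positive $T$-simple Hamiltonian on the sphere, with indices $\mu$. Then $G_j(TK)=0$ for $j\notin\Sigma(\mu)$. If $\mu$ is descending and $1\leq k<T$, then the homomorphism
$$G_j\big((k+\tfrac12)K\big)\longrightarrow G_j(TK)$$
is non-zero for $j=\mu_k-1$ and $j=\mu_k$.
\end{prop}

\begin{proof}
Put $E_k=E\big((k+\frac12)K\big)$ for $0\leq k<T$. We first determine $E_0$.

The contact vector fields of the positive Hamiltonians $(1-s)K+s\rho$, $s\in[0,1]$, have no zeros on the sphere. So for small $t_0>0$ none of these Hamiltonians has a point of period $t_0$. Moreover $K$ has no point with period in $[t_0,\frac12]$. By Proposition \ref{monotone}(ii), $E_0$ is homeomorphic to $E(t_0\rho)$. Now $F_{t_0\rho}=F_0+\tan(t_0/m)\sum_j|w_j|^2$. For small $t_0$ this quadratic form is non-degenerate, with $N(m-1)+2N$ positive squares. Thus $E_0$ is homotopy equivalent to a sphere of dimension $Nm+n$.

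Next we study the pair $(E_k,E_{k-1})$. By Lemma \ref{HJ} we have $\partial_tF_{tK}(v)>0$ for $v\neq0$. The equation $F_{\tau(v)K}(v)=0$ therefore defines a $\mathcal{C}^{1,1}$ function $\tau$ on a neighborhood, in the unit sphere, of the compact set
$$\{\,F_{(k-\frac12)K}\leq0\leq F_{(k+\frac12)K}\,\}=\tau^{-1}\big([k-\tfrac12,k+\tfrac12]\big).$$
In this neighborhood $E(tK)$ is the sublevel set $\{\tau\leq t\}$. The critical points of $\tau$ with value $t$ correspond to the rays of points of period $t$ of $K$. If $K$ has no orbit, it follows that $H_\ast(E_k,E_{k-1})=0$.

Otherwise the critical set of $\tau$ is a single circle at level $k$, and $\tau$ is smooth near it. On the tangent space of the unit sphere, the Hessian of $\tau$ is a negative multiple of the Hessian of $F_{kK}$. By Lemmas \ref{critical} and \ref{signature}, the Hessian of $F_{kK}$ on $\C^{Nm}$ has nullity 2 and signature $2\mu_k$. It thus has $Nm+\mu_k-1$ positive squares, and its kernel contains the radial direction. So the circle is a Morse--Bott critical manifold of $\tau$ of index $Nm+\mu_k-1$. By the Thom isomorphism,
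$$H_{j+Nm}(E_k,E_{k-1};\Z_2)=\begin{cases}\Z_2&\text{if } j=\mu_k-1 \text{ or } j=\mu_k,\\ 0&\text{otherwise.}\end{cases}$$

The first statement now follows from the long exact sequences of these pairs. Suppose that $\mu$ is descending. Then $\widetilde H_{j+Nm}(E_{k-1};\Z_2)=0$ for all $j\leq\mu_k-1$, so the connecting homomorphism of $(E_k,E_{k-1})$ vanishes for every $k$. Hence the reduced homology of $E_k$ surjects onto that of the pair, and it injects into the reduced homology of all later $E_l$.
\end{proof}

\section{Invariants for Domains in $S^{2n+1}$}\label{domains}

The Hamiltonians that we can transport from one domain to another are defined only on those domains, and are negative near the boundary. We first explain how to turn them into positive Hamiltonians on the sphere without creating periodic points.

\subsection{Cutting off the negative part}\label{cutoff}

Let $H$ be a $T$-simple Hamiltonian on $\cU$. Choose a smooth function $\beta:S^{2n+1}\rightarrow[0,1]$ with compact support in $\cU$ and equal to 1 near $P(H)$. Then $\beta H-(1-\beta)\rho$ is a Hamiltonian on the sphere that agrees with $H$ near $P(H)$ and is negative outside $P(H)$. So it is $T$-simple with the same indices. We call it an \textbf{extension} of $H$.

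As in \cite{CU}, fix a smooth convex function $\chi:\R\rightarrow\R$ with $\chi(h)=\frac12$ for $h\leq0$ and $\chi(h)=h$ for $h\geq1$, and put $\chi_\eps(h)=\eps\chi(h/\eps)$. For a Hamiltonian $H$ on the sphere we define the positive Hamiltonian
$$H^\eps:=\rho\,\chi_\eps(h),\qquad h=H/\rho.$$
Its vector field is
\begin{equation}\label{field}
X_{H^\eps}=a\,X_H+b\,X_\rho,\qquad a=\chi_\eps'(h),\quad b=\chi_\eps(h)-h\chi'_\eps(h).
\end{equation}
By convexity $0\leq a\leq1$ and $0\leq b\leq\eps$, and $a+b>0$ because $\chi_\eps>0$. Since $b\geq 0$, the quotient $\chi_\eps(h)/h$ is non-increasing for $h>0$. It follows that for every constant $c\geq1$
\begin{equation}\label{order}
H\leq cH'\ \text{ on } CP(H)\quad\Longrightarrow\quad H^\eps\leq c\,(H')^\eps\ \text{ everywhere.}
\end{equation}

\begin{lemma}\label{nonresonance}
Let $H_s$ be a smooth family of $T$-simple Hamiltonians on the sphere, parametrized by a compact interval. If $\eps$ is small enough, then every $H_s^\eps$ is $T$-simple with the same indices as $H_s$.
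\end{lemma}

\begin{proof}
The pairs $(s,z)$ with $|z|=1$, $H_s(z)\geq0$ and $\Phi^1_{H_s}(z)=z$ form a compact set, on which $H_s(z)>0$. So for small $\eps$ the orbit of $H_s$ in Definition \ref{simple} lies in the open set $\{H_s>\eps\rho\}$, where $H_s^\eps=H_s$. It remains to show that, for small $\eps$, every orbit of $H_s^\eps$ with a period in $(0,T]$ lies in this set.

Suppose not. Then there are $\eps_j\rightarrow0$, $s_j\rightarrow s$ and orbits $z_j(t)$ of $H^{\eps_j}_{s_j}$ of period $t_j\leq T$, with $|z_j(0)|=1$ and $H_{s_j}\big(z_j(0)\big)\leq\eps_j$. We may assume that $z_j(0)$ converges to a point $z$, and then $H_s(z)\leq0$. The vector fields (\ref{field}) are bounded by a fixed multiple of the distance to the origin, so all these orbits stay in a fixed compact subset of $\C^N\setminus0$. If $H_s(z)<0$, then for large $j$ we have $z_j(t)=e^{i\eps_jt}z_j(0)$ on $[0,T]$, and this path does not close up. Hence $H_s(z)=0$.

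Let $\alpha_j(t)$ be the integral over $[0,t]$ of the coefficient $a$ along $z_j$. By (\ref{field}) and Gronwall's inequality,
$$\big|\,z_j(t)-\Phi^{\alpha_j(t)}_{H_{s_j}}\big(z_j(0)\big)\big|\leq C\eps_j\qquad\text{for }0\leq t\leq t_j,$$
with $C$ independent of $j$. After passing to a subsequence, $\alpha_j(t_j)$ converges to some $\alpha\in[0,T]$, and $\Phi^\alpha_{H_s}(z)=z$. But $H_s$ is $T$-simple, so no point of its zero level has a period in $(0,T]$. We conclude that $\alpha=0$ and that $X_{H_s}(z)\neq0$. In particular the orbits $z_j$ converge uniformly to the point $z$.

Since $\lambda\big(X_{H_s}(z)\big)=0$ and $\lambda\big(X_\rho(z)\big)=1$, the vectors $X_{H_s}(z)$ and $X_\rho(z)$ are linearly independent. Choose a linear function on $\C^N$ that is positive on both. By (\ref{field}), for large $j$ it is strictly increasing along the closed orbit $z_j$. This is a contradiction.
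\end{proof}

\subsection{Simple exhaustions}\label{exhaustions}

\begin{defi}
A \textbf{simple exhaustion} of a domain $\cU$ is a smooth family $H_s$, $s\in(0,s_0]$, of Hamiltonians on $\cU$ such that
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item $\partial_sH_s\leq0$, and at every point of $C\cU$ some $H_s$ is positive;
\item for every $T$, the Hamiltonians $H_s$ with $s$ small enough are all $T$-simple, with the same orbit $\gamma$ (or all without orbit) and the same indices.
\end{enumerate}
Letting $T$ grow we obtain a list $\mu$, infinite or empty, called the \textbf{index sequence} of the exhaustion.
\end{defi}

\begin{thm}[Comparison]\label{comparison}
Suppose that $\cU$ has a simple exhaustion with descending index sequence $\mu$. Then for every $k\geq1$ there is a compact set $P_k\subset\cU$ with the following property. If $\cV$ is a domain with $P_k\subset\cV\subset\cU$, and $\cV$ has a simple exhaustion with index sequence $\mu'$, then $\mu_k-1$ and $\mu_k$ belong to $\Sigma(\mu')$.
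\end{thm}

\begin{proof}
Let $H_s$ be the exhaustion of $\cU$ and let $T_1=k+\frac12$. Choose $s_1$ so that for all $s\leq s_1$ the Hamiltonian $H_s$ is $T_1$-simple with indices $\mu_1,\dots,\mu_k$. We set $P_k=P(H_{s_1})$.

Let $H'_s$ be the exhaustion of $\cV$. By compactness some $H'_{s_2}$ is positive over $P_k$. So there is $T_2\geq T_1$ with
$$T_1H_{s_1}\leq T_2H'_{s_2}\quad\text{on } CP(H_{s_1}).$$
This inequality persists if we decrease $s_2$. We may thus assume that $H'_{s_2}$ is $T_2$-simple, with indices taken from $\mu'$. In the same way we find $T_3\geq T_2$ and $s_3\leq s_1$ such that
$$T_2H'_{s_2}\leq T_3H_{s_3}\quad\text{on } CP(H'_{s_2})$$
and $H_{s_3}$ is $T_3$-simple, with indices taken from $\mu$.

Replace $H'_{s_2}$ by an extension. Do the same for the $H_s$ with $s\in[s_3,s_1]$, using one function $\beta$ for all of them. Choose $\eps$ so small that Lemma \ref{nonresonance} applies to this family with $T=T_1$, to $H'_{s_2}$ with $T=T_2$, and to $H_{s_3}$ with $T=T_3$. By (\ref{order}), the Hamiltonians
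$$K_1=T_1H_{s_1}^\eps,\qquad K_2=T_2(H'_{s_2})^\eps,\qquad K_3=T_3H^\eps_{s_3}$$
satisfy $K_1\leq K_2\leq K_3$. We now fix a large $m$. The inclusions $E(K_1)\subset E(K_2)\subset E(K_3)$ give the diagram (\ref{diagram}). Its horizontal map also factors as
$$G_j(T_1H^\eps_{s_1})\longrightarrow G_j(T_1H^\eps_{s_3})\longrightarrow G_j(T_3H^\eps_{s_3}).$$
The monotone family $T_1H^\eps_s$, $s\in[s_3,s_1]$, has no points of period 1, because each $H^\eps_s$ is positive and $T_1$-simple and $T_1$ is not an integer. So the first arrow is an isomorphism by Proposition \ref{monotone}(ii). By Proposition \ref{computation} the second arrow is non-zero for $j=\mu_k-1$ and $j=\mu_k$. For these two values of $j$ we therefore have $G_j(K_2)\neq0$. Applying Proposition \ref{computation} to $(H'_{s_2})^\eps$ we get $j\in\Sigma(\mu')$.
\end{proof}

\begin{cor}\label{unique}
If two simple exhaustions of the same domain have descending index sequences $\mu$ and $\mu'$, then $\mu=\mu'$.
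\end{cor}

\begin{proof}
Theorem \ref{comparison} with $\cV=\cU$ gives $\Sigma(\mu)\subset\Sigma(\mu')$, and by symmetry the two sets are equal.
\end{proof}

\subsection{Contact invariance}\label{invariance}

Let $f:\cU\rightarrow\cV$ be a coorientation preserving contactomorphism between domains. The map $d\widehat f:C\cU\rightarrow\mathrm{Sp}(2N)$ induces a homomorphism $\kappa_f:H_1(\cU;\Z)\rightarrow\Z$. By the chain rule, $\kappa_{f'\circ f}=\kappa_f+\kappa_{f'}\circ f_\ast$.

\begin{prop}\label{transport}
If $H_s$ is a simple exhaustion of $\cU$ with orbit $\gamma$ and index sequence $\mu$, then $H_s\circ\widehat f^{\,-1}$ is a simple exhaustion of $\cV$ with index sequence $\mu_k+2k\,\kappa_f(\gamma)$.
\end{prop}

\begin{proof}
The map $\widehat f$ conjugates the two flows, so only the indices need to be checked. For $z\in\gamma$ and $t\in[0,k]$, put $A_t=d\Phi^t_{H_s}(z)$ and $B_t=d\widehat f\big(\Phi^t_{H_s}(z)\big)$. The new linearized flow is
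$$B_tA_tB_0^{-1}=(B_tB_0^{-1})(B_0A_tB_0^{-1}),$$
and $B_tB_0^{-1}$ is a loop of degree $k\,\kappa_f(\gamma)$.
\end{proof}

In the next lemma and in \ref{proof2} we use the coordinates $\zeta=x+iy\in\C^n$ and $t=z-\frac12\,x\cdot y$ on $\R^{2n+1}$. In these coordinates $dz-ydx=dt+\lambda$.

\begin{lemma}\label{standard}
A domain that is contactomorphic to $(\R^{2n+1},\xi_0)$ has a simple exhaustion with empty index sequence.
\end{lemma}

\begin{proof}
The map $(\zeta,t)\mapsto(\bar\zeta,-t)$ reverses the coorientation, so we may assume that the given contactomorphism preserves it. Consider on $\R^{2n+1}$ the contact vector fields $Y_s$ whose contact Hamiltonians with respect to $\alpha=dt+\lambda$ are $h_s=\frac1s-|\zeta|^2-t^2$. The sets $\{h_s\geq0\}$ are compact and their interiors exhaust $\R^{2n+1}$. We have
$$dt(Y_s)=h_s-\tfrac12\langle\zeta,\nabla_\zeta h_s\rangle=h_s+|\zeta|^2,\qquad\mathcal{L}_{Y_s}\alpha=(\partial_th_s)\,\alpha=-2t\,\alpha.$$
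By the first formula, a closed orbit in $\{h_s\geq0\}$ must be one of the two points $(0,\pm s^{-1/2})$. By the second, the conformal factor at these points is non-trivial at all positive times. So the lifted flow has no periodic points over $\{h_s\geq0\}$.
\end{proof}

\section{Exotic Balls in $\R^{2n+1}$ and Prequantized Balls in $\R^{2n}\times S^1$}\label{examples}

\subsection{The balls $D_\theta$}\label{balls}

Let $n\geq2$. We write the points of $\C^{n+1}=\C^2\times\C\times\C^{n-2}$ as $(q+ip,\,x+iy,\,z')$ with $q,p\in\R^2$ and $x,y\in\R$, and we put
$$r=|q|,\qquad J=q_1p_2-q_2p_1.$$
Our starting point is a quadratic Hamiltonian that is elliptic in $(q,p,z')$ and hyperbolic in $(x,y)$. Its positive region is an open disc bundle over the 2-sphere of directions of $(q,x)$. We modify it near the south pole of this 2-sphere so that the base becomes a disc. The point is to do this without creating periodic orbits.

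Fix a smooth non-decreasing function $g:[0,\infty)\rightarrow[-1,1]$ such that
$$g=-1\ \text{ near }0,\qquad g=1\ \text{ on }[\tfrac1{20},\infty),\qquad g'\geq20\ \text{ wherever }|g|\leq\tfrac34,$$
and put $g(\infty)=1$. Let $u=r/|x|$ if $x<0$ and $u=\infty$ if $x\geq0$. Then $g(u)$ is a smooth function of $(q,x)\in\R^3\setminus0$. For $\theta>3$ let $a=\frac{\theta+1}{\theta-1}$, so that $1<a<2$ and $\theta=\frac{a+1}{a-1}$. Define
$$H=aJ-\tfrac12\big(|q|^2+|p|^2\big)+\tfrac12\big(g(u)\,x^2-y^2\big)-\tfrac{a+1}2\,|z'|^2.$$
This function is continuous and homogeneous of degree 2. It is smooth where $(q,x)\neq0$, and negative at all other points of $\C^{n+1}\setminus0$. We set
$$D_\theta:=\{H\geq0\}\subset S^{2n+1},\qquad\cU_\theta:=\{H>0\}\subset S^{2n+1}.$$
None of these sets contains a ray with $(q,x)=0$. By removing one such ray from the sphere we can regard all of them as subsets of $(\R^{2n+1},\xi_0)$.

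\begin{lemma}\label{ball}
The sets $D_\theta$ form a smooth family of smoothly embedded closed balls, with interiors $\cU_\theta$. Each $\cU_\theta$ has a contactomorphism that reverses the coorientation.
\end{lemma}

\begin{proof}
With $q^\perp=(-q_2,q_1)$ we can write $H=W(q,x)-\frac12|\eta|^2$, where
$$W=\tfrac12\big(g(u)\,x^2+(a^2-1)\,r^2\big),\qquad\eta=\big(p-aq^\perp,\ y,\ \sqrt{a+1}\,z'\big)\in\R^{2n-1}.$$
Normalizing rays by $r^2+x^2=1$ identifies $D_\theta$ with the subset $\{|\eta|^2\leq2W\}$ of $S^2\times\R^{2n-1}$.

For $x\geq0$ we have $W>0$. For $x<0$ we have $2W=x^2\big(g(u)+(a^2-1)u^2\big)$. The last factor goes from $-1$ to $\infty$, and has positive derivative for $u>0$. So $\{W\geq0\}$ is a round disc in $S^2$, and $dW\neq0$ along its boundary. In particular $0$ is a regular value of $H$ on the sphere for every $\theta$, which gives the smooth dependence on $\theta$. Identify $\{W\geq0\}$ with the unit disc $\{|\xi|\leq1\}$ in $\R^2$. Then $2W=(1-|\xi|^2)\,e(\xi)$ for a smooth positive function $e$. The map $(\xi,\eta)\mapsto\big(\xi,\eta/\sqrt{e(\xi)}\big)$ is a diffeomorphism from $D_\theta$ to the closed unit ball of $\R^{2n+1}$.

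Finally, the linear involution
$$(q_1,q_2,p_1,p_2,x,y,z')\longmapsto(q_1,-q_2,-p_1,p_2,x,-y,\bar z')$$
preserves $H$ and changes the sign of $\lambda$.
\end{proof}

\subsection{Periodic orbits}\label{orbits}

On $\C^2$ we will also use the unitary coordinates
$$\zeta_0=\tfrac1{\sqrt2}\big((q_1+ip_1)-i(q_2+ip_2)\big),\qquad\zeta_1=\tfrac1{\sqrt2}\big((q_1+ip_1)+i(q_2+ip_2)\big),$$
in which $J=\frac12\big(|\zeta_0|^2-|\zeta_1|^2\big)$. Let
$$L=\tfrac12\rho-J=|\zeta_1|^2+\tfrac12\big(x^2+y^2+|z'|^2\big),\qquad H_s=\frac{2\pi}{a-1}\,(H-sL),\quad 0<s\leq\tfrac1{10}.$$
The function $L$ is non-negative. It vanishes only on the $\zeta_0$-plane, where $H=\frac{a-1}2|\zeta_0|^2$. Hence the rays on which $H_s\geq0$ form a compact subset of $\cU_\theta$. The following lemma is the heart of the construction.

\begin{lemma}\label{key}
Every periodic orbit of $H_s$ in $\{H_s\geq0\}$, constant or not, is contained in $\{x=y=0\}$.
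\end{lemma}

\begin{proof}
We may replace $H_s$ by its positive multiple
$$\frac{H-sL}{1+s}=bJ-\tfrac12\big(|p|^2+y^2\big)+V(r,x)-\frac{a+1+s}{2(1+s)}\,|z'|^2,$$
where
$$V=\tfrac12\big(g_s(u)\,x^2-r^2\big),\qquad g_s=\frac{g-s}{1+s},\qquad b=\frac{a+s}{1+s}\in(1,2).$$
Note that $g_s\leq1$ and $g_s(0)=-1$. Outside the cone $\{u\leq\frac1{20}\}$, the function $g_s$ equals the constant $\nu=\frac{1-s}{1+s}\geq\frac34$.

With $p^\perp=(-p_2,p_1)$, the equations of motion are
$$\dot q=p-bq^\perp,\qquad\dot p=\nabla_qV-bp^\perp,\qquad\dot x=y,\qquad\dot y=V_x.$$
They imply that $J$ is constant along orbits, and that
\begin{equation}\label{newton}
\ddot x=V_x,\qquad\ddot r=\frac{J^2}{r^3}+V_r\quad(\text{where } r>0).
\end{equation}
On $\{H_s\geq0\}$ we have
\begin{equation}\label{energy}
2bJ\geq|p|^2+r^2-g_s(u)\,x^2.
\end{equation}
Since $2bJ\leq2br|p|\leq|p|^2+4r^2$, this gives
\begin{equation}\label{hill}
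g_s(u)\,x^2\geq-3r^2.
\end{equation}

Consider a periodic orbit in $\{H_s\geq0\}$. At a positive maximum of $x$ we would have $\ddot x=\nu x>0$, so $x\leq0$ along the orbit. Since $(q,x)\neq0$ and $g_s(0)=-1$, it then follows from (\ref{hill}) that $r>0$ along the orbit. Let $-M$ be the minimum of $x$, and suppose that $M>0$. We will estimate the constant $J$ at two different times.

\emph{An upper bound for $J$.} At a time when $x=-M$ we have $V_x=\ddot x\geq0$. Outside the cone $\{u\leq\frac1{20}\}$ we would have $V_x=\nu x<0$, so at this time $r\leq M/20$. By (\ref{energy}) we have $|p|^2\leq2br|p|+M^2$, and hence $|p|\leq2br+M\leq\frac65M$. Therefore
\begin{equation}\label{upper}
bJ\leq br|p|\leq\tfrac3{25}\,M^2.
\end{equation}

\emph{A lower bound for $J$.} Now take a time at which $\frac r2-x$ is maximal. The maximum is at least $M$, and at this time (\ref{newton}) gives
\begin{equation}\label{maximum}
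\tfrac12V_r-V_x\leq0.
\end{equation}
We claim that this cannot happen in the cone $\{u\leq\frac1{20}\}$. There we have
$$\tfrac12V_r-V_x=|x|\,\Big(g_s(u)+\tfrac12\big(\tfrac12-u\big)\,g_s'(u)-\tfrac u2\Big),$$
and $g_s(u)\geq-\frac3{400}$ by (\ref{hill}). If $g_s(u)\geq\frac12$, the last factor is at least $\frac12-\frac1{40}>0$. If $g_s(u)<\frac12$, then $|g(u)|\leq\frac34$ and so $g_s'(u)\geq10$. In this case the last factor is at least $-\frac3{400}+\frac94-\frac1{40}>0$. This proves the claim.

Outside the cone, (\ref{maximum}) reads $\nu|x|\leq\frac r2$. Hence $|x|\leq\frac23r$ and $M\leq\frac r2+|x|\leq\frac76r$. By (\ref{energy}),
$$bJ\geq\tfrac12\big(r^2-x^2\big)\geq\tfrac5{18}\,r^2\geq\tfrac{10}{49}\,M^2.$$
Since $\frac{10}{49}>\frac3{25}$, this contradicts (\ref{upper}). So $x$ vanishes identically along the orbit, and so does $y=\dot x$.
\end{proof}

\begin{prop}\label{exotic}
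The family $H_s$ is a simple exhaustion of $\cU_\theta$. Its index sequence is the sequence $\mu(\theta)$ given by (\ref{indices}), and it is descending.
\end{prop}

\begin{proof}
Clearly $\partial_sH_s\leq0$, and at every point of $C\cU_\theta$ some $H_s$ is positive. We have already seen that $P(H_s)$ is compact.

A point of $\{H_s\geq0\}$ with $x=0$ has $r>0$, so $g(u)=1$ in a neighborhood of it. In this neighborhood
$$H_s=\pi\big(|\zeta_0|^2-\theta_s|\zeta_1|^2-\theta'_s|z'|^2\big)+\frac{\pi}{a-1}\big((1-s)\,x^2-(1+s)\,y^2\big),$$
where $\theta_s=\theta+\frac{2s}{a-1}$ and $\theta'_s=\theta+\frac s{a-1}$. So on $\{x=y=0,\ H_s\geq0\}$ the flow is
$$(\zeta_0,\zeta_1,z')\longmapsto\big(e^{2\pi it}\zeta_0,\ e^{-2\pi i\theta_st}\zeta_1,\ e^{-2\pi i\theta'_st}z'\big).$$
By Lemma \ref{key} this set contains all periodic points in $\{H_s\geq0\}$. On it $\zeta_0\neq0$, so all periods are integers.

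Fix $T$. For $s$ small and $1\leq k<T$, the numbers $k\theta_s$ and $k\theta'_s$ lie strictly between $\lfloor k\theta\rfloor$ and $\lfloor k\theta\rfloor+1$. Hence the points with a period in $(0,T]$ are exactly the positive multiples of the unit circle $\gamma$ of the $\zeta_0$-plane. The linearized flow along $\gamma$ is the direct sum of the rotation $e^{2\pi it}$, of $n-1$ negative rotations and of a hyperbolic block. The fixed space of $d\Phi^k_{H_s}$ is the $\zeta_0$-plane, so $H_s$ is $T$-simple. By the formulas recalled in \ref{index}, its $k$-th index is $2k-(n-1)(2\lfloor k\theta\rfloor+1)$.

Since $n\geq2$ and $\theta>3$, we have $\mu_1(\theta)\leq-5$ and $\mu_k(\theta)-\mu_{k+1}(\theta)\geq4$.
\end{proof}

\subsection{Classification of the balls $\cU_\theta$}\label{proof1}

\begin{proof}[Proof of Theorem \ref{thm1}]
We use the balls of Lemma \ref{ball}. Let $f:\cU_{\theta'}\rightarrow\cU_\theta$ be a contactomorphism. By the same lemma we may assume that $f$ preserves the coorientation. Since $\cU_{\theta'}$ is contractible, $\kappa_f=0$. By Propositions \ref{exotic} and \ref{transport}, $\cU_\theta$ has simple exhaustions with the descending index sequences $\mu(\theta)$ and $\mu(\theta')$. Corollary \ref{unique} gives $\lfloor k\theta\rfloor=\lfloor k\theta'\rfloor$ for all $k$, so $\theta=\theta'$. This proves (i).

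For (ii), let $P$ be the compact set $P_1$ of Theorem \ref{comparison}. Suppose that a domain $\cV$ with $P\subset\cV\subset\cU_\theta$ is contactomorphic to $(\R^{2n+1},\xi_0)$. By Lemma \ref{standard} it has a simple exhaustion with empty index sequence. Theorem \ref{comparison} then gives $\mu_1(\theta)=n$, which is impossible because $\mu_1(\theta)$ is negative.
\end{proof}

\subsection{Classification of prequantized balls}\label{proof2}

Now let $n\geq1$, and write the points of $\C^{n+1}$ as $(z_0,\zeta)\in\C\times\C^n$. The map $(\zeta,t)\mapsto\big(e^{2\pi it}/\sqrt\pi,\ \zeta\big)$ pulls back the form $\lambda$ of $\C^{n+1}$ to the form $dt+\lambda$ of $\C^n\times S^1$. It therefore identifies $\widehat{B(R)}$ with the domain
$$\cV_\theta:=\{\,|z_0|^2>\theta|\zeta|^2\,\}\subset S^{2n+1},\qquad\theta=\tfrac1R\geq0.$$
The group $H_1(\cV_\theta;\Z)\cong\Z$ is generated by the unit circle $\gamma$ of the $z_0$-plane. As in the proof of Proposition \ref{exotic}, the quadratic forms $H_{\theta,s}=\pi\big(|z_0|^2-(\theta+s)|\zeta|^2\big)$ are a simple exhaustion of $\cV_\theta$, with orbit $\gamma$ and index sequence
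$$\widehat\mu_k(\theta)=2k-n\big(2\lfloor k\theta\rfloor+1\big).$$
This sequence is descending when $\theta\geq2$.

\begin{proof}[Proof of Theorem \ref{thm2}]
With $\varphi=\arg z_0$, consider the twist map
$$\widehat\psi(z_0,\zeta)=\Big(e^{i\varphi}\sqrt{|z_0|^2+|\zeta|^2},\ e^{-i\varphi}\zeta\Big).$$
It preserves $\lambda$, since its first component adds $\frac12|\zeta|^2d\varphi$ and its second component subtracts the same term. So it defines a contactomorphism $\psi:\cV_\theta\rightarrow\cV_{\theta+1}$ for every $\theta\geq0$, and this proves the ``if'' part. Note that $\psi$ fixes $\gamma$, and that $H_{\theta+1,s}\circ\widehat\psi=H_{\theta,s}$. Since $\widehat\mu_k(\theta+1)=\widehat\mu_k(\theta)-2kn$, Proposition \ref{transport} gives $\kappa_\psi(\gamma)=-n$.

Conversely, let $f:\cV_\theta\rightarrow\cV_{\theta'}$ be a contactomorphism. After composing with complex conjugation if necessary, we may assume that it preserves the coorientation. Write $f_\ast\gamma=e\gamma$ with $e=\pm1$, and $\kappa=\kappa_f(\gamma)$. For a large integer $l$, we transport the exhaustion of $\cV_\theta$ to $\cV_{\theta'+l}$ by $\psi^l\circ f$. The resulting index sequence is
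$$\mu'_k=\widehat\mu_k(\theta)+2k(\kappa-enl).$$

If $e=-1$ and $l$ is large, all $\mu'_k$ are positive. On the other hand, Theorem \ref{comparison} says that $\Sigma(\mu')$ contains the negative number $\widehat\mu_1(\theta'+l)$. So $e=1$. Then $\mu'_k=\widehat\mu_k(\theta+l)+2k\kappa$, and for large $l$ this sequence is descending. By Corollary \ref{unique} it equals $\widehat\mu(\theta'+l)$, that is,
$$n\big(\lfloor k\theta\rfloor-\lfloor k\theta'\rfloor\big)=k\kappa\qquad\text{for all }k\geq1.$$
Taking $k=1$ shows that $\kappa/n$ is an integer. Dividing by $nk$ and letting $k\rightarrow\infty$ shows that $\theta-\theta'=\kappa/n$.
\end{proof}

\end{document}
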